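\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\Bq}{\dot B^{\frac12}_{2,q}}
\newcommand{\Bi}{\dot B^{\frac12}_{2,\infty}}
\newcommand{\eqdefa}{\overset{\rm def}{=}}
\newtheorem{defi}{Definition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Critical norms for 3-D inhomogeneous NS equations]
{Blow-up of critical norms for the 3-D inhomogeneous Navier-Stokes system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an endpoint regularity theorem of Escauriaza-Seregin-\v Sver\'ak type for the 3-D incompressible inhomogeneous Navier-Stokes system. A strong solution cannot blow up while the density stays bounded in a critical Besov space and the horizontal velocity stays bounded in $\dot H^{\frac12}$. No smallness is required, and nothing is assumed on the vertical velocity. The same holds for discontinuous densities with jumps of any size, as long as the interfaces stay uniformly $C^1$, even if they touch. The main step is valid for every density which is bounded above and below: it bounds the whole velocity in $\Bi$ in terms of its horizontal components.
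\end{abstract}
\maketitle

\section{Introduction}

We study the possible singularities of the 3-D incompressible inhomogeneous Navier-Stokes system
\begin{equation}\label{INS}
\left\{\begin{array}{l}
\partial_t\rho+\dv(\rho u)=0,\qquad (t,x)\in\R^+\times\R^3,\\
\partial_t(\rho u)+\dv(\rho u\otimes u)-\Delta u+\nabla\Pi=0,\\
\dv u=0,\\
(\rho,u)|_{t=0}=(\rho_0,u_0).
\end{array}\right.
\end{equation}
Here $\rho$ is the density, $u=(u^h,u^3)$ the velocity and $\Pi$ the pressure. The viscosity is normalized to $1$. The system is invariant under the scaling
\begin{equation}\label{scaling}
(\rho,u)\longmapsto\bigl(\rho(r^2t,rx),\,r\,u(r^2t,rx)\bigr),
\end{equation}
and a norm is called critical if \eqref{scaling} preserves it.

Strong solutions go back to O. Lady\v zenskaja and V. Solonnikov \cite{LS}. For global weak solutions we refer to the book of P.-L. Lions \cite{Lions}. R. Danchin \cite{Dan} proved global wellposedness for small data in critical Besov spaces. The theory was then extended to densities which are merely bounded \cite{PZZ,DM}. For such densities, P. Zhang \cite{Zh} and T. Hao, F. Shao, D. Wei and Z. Zhang \cite{HSWZ} obtained global solutions for velocities which are small in $\dot B^{\frac12}_{2,1}$ and in $\dot H^{\frac12}$ respectively. See also \cite{AGZ} for $\Bi$, and \cite{HN} for recent work in $VMO^{-1}$.

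Some large data are allowed as well. M. Paicu and P. Zhang \cite{PZ}, and J.-Y. Chemin, M. Paicu and P. Zhang \cite{CPZ}, proved that the solution is global if, in suitable critical norms,
\begin{equation}\label{CPZ}
\bigl(\|\rho_0^{-1}-1\|+\|u_0^h\|\bigr)\exp\bigl(C\|u_0^3\|^2\bigr)\le c .
\end{equation}
Following J.-Y. Chemin and I. Gallagher \cite{CG}, the paper \cite{CPZ} also treats large data with one slow variable; see further \cite{CZ2}. Under \eqref{CPZ}, the density fluctuation and the horizontal velocity remain small for all time, and this is what prevents blow-up. It is natural to ask whether their smallness is needed, or whether it suffices that they remain \emph{bounded} in critical norms.

For constant density and the full velocity, this is answered by the following theorem of L. Escauriaza, G. Seregin and V. \v Sver\'ak \cite{ESS}.

\begin{thm}\label{thESS}
If $\rho\equiv1$ and a strong solution blows up at a finite time $T$, then $\limsup_{t\to T}\|u(t)\|_{L^3}=\infty$.
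\end{thm}

Other proofs and extensions to Besov spaces are given in \cite{KK,GKP}, and versions with different critical norms for different components in \cite{WZ,LZ}. For criteria which involve only some components, still with constant density, see \cite{BC,CZ1,CGZ} and the survey \cite{Mil}.

For variable density, H. Kim \cite{Kim} proved the Serrin criterion $u\in L^s_t(L^{p,\infty}_x)$ with $\frac2s+\frac3p=1$ and $p>3$. We know of no endpoint result without smallness, even when all three components are controlled. The proof of Theorem \ref{thESS} meets two obstacles there. The pressure contains the term $\partial_t\Delta^{-1}\dv(\rho u)$, which the local energy inequality does not control. Moreover, the vorticity equation contains the baroclinic torque, to which the backward uniqueness theorem of \cite{ESS} does not apply. The purpose of this paper is to prove such an endpoint result, in terms of $\rho$ and $u^h$ alone.

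We first describe the solutions and the norms that we use. The number $m\in\,]0,1]$ is fixed, and may be as small as we like.

\begin{defi}
A \emph{strong solution} on $[0,T[$, with $T<\infty$, is a solution of \eqref{INS} such that $m\le\rho\le m^{-1}$ and
\[
u\in C([0,T[\,;H^1),\qquad \partial_tu,\ \nabla^2u,\ \nabla\Pi\in L^2_{\rm loc}([0,T[\,;L^2).
\]
It \emph{blows up at $T$} if $\limsup_{t\to T}\|\nabla u(t)\|_{L^2}=\infty$.
\end{defi}

Any data with $m\le\rho_0\le m^{-1}$ and $u_0\in H^1$ divergence free generate such a solution, which can be continued as long as it does not blow up (see \cite{PZZ}). The velocity is bounded in $L^2$ by the energy identity. Hence the first equation of \eqref{INS} shows that $\rho$ is weak-$*$ continuous on $[0,T]$, which defines $\rho(T)$.

\begin{defi}
For $r>0$, let $S_r$ be the Fourier projector on $\{|\xi|\le 1/r\}$. For $f\in L^2$, $\rho\in L^\infty$ and $q\in[1,\infty]$, we set
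\begin{gather*}
k_r(f)\eqdefa r^{-\frac12}\|f-S_rf\|_{L^2}+r^{\frac12}\|\nabla S_rf\|_{L^2},\qquad
\|f\|_{\Bq}\eqdefa\|k_r(f)\|_{L^q(\R^+;\frac{dr}r)},\\
\Omega_r(\rho)\eqdefa r\,\|\nabla e^{r^2\Delta}\rho\|_{L^\infty}.
\end{gather*}
\end{defi}

This norm is equivalent to the usual Besov norm, and $\dot B^{\frac12}_{2,2}=\dot H^{\frac12}$. The number $\Omega_r(\rho)$ measures the oscillation of the local averages of $\rho$ at scale $r$. Our assumption on the velocity is
\begin{equation}\label{H}
\sup_{0\le t<T}\|u^h(t)\|_{\Bq}\le A ,
\end{equation}
where $A$ is arbitrary.

Our first result needs no regularity of the density.

\begin{thm}\label{th1}
There are positive constants $K$ and $\gamma$, depending only on $m$ and $A$, such that any strong solution on $[0,T[$ which satisfies \eqref{H} with $q=\infty$ obeys
\begin{equation}\label{apriori}
k_r(u(t))\le K+K\min\Bigl(1,\frac{r^2}t\Bigr)^{\gamma}\|u_0\|_{\Bi}\qquad(r>0,\ 0<t<T).
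\end{equation}
In particular $u$ is bounded in $\Bi$, and for $0\le s<t<T$,
\begin{equation}\label{holder}
\|u(t)-u(s)\|_{L^2}^2+\int_s^t\|\nabla u\|_{L^2}^2\,dt'\le K\bigl(1+\|u_0\|_{\Bi}\bigr)^2\sqrt{t-s}.
\end{equation}
\end{thm}

The reason is the following. If $u^3$ is much larger than $u^h$, the divergence free condition forces $x_3$ to be a slow variable. Tested against fields which vary slowly in $x_3$, the density looks frozen, however rough it is and however fast it moves vertically. The system then behaves like a linear gradient flow, which dissipates.

The next theorem is the main result of the paper.

\begin{thm}\label{th2}
There is $\varepsilon>0$, depending only on $m$ and $A$, with the following property. If a strong solution satisfies \eqref{H} for some $q<\infty$ and blows up at $T$, then
\begin{equation}\label{osc}
\liminf_{r\to0}\ \inf_{T-r^2\le t\le T}\Omega_r(\rho(t))\ge\varepsilon .
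\end{equation}
Consequently, for all $p\in[1,\infty]$ and $q\in[1,\infty[$, any strong solution which blows up at $T$ satisfies
\begin{equation}\label{critical}
\limsup_{t\to T}\Bigl(\|\rho(t)-1\|_{\dot B^{\frac3p}_{p,q}}+\|u^h(t)\|_{\Bq}\Bigr)=\infty .
\end{equation}
\end{thm}

\begin{rmk}
Assume \eqref{H} with $q<\infty$.

\noindent(1) There is no blow-up if $\rho(T)$ is uniformly continuous, or has vanishing mean oscillation, because $\Omega_r(\rho(T))$ then tends to $0$.

\noindent(2) One has $\Omega_r(\rho(t))\le C(\sup\rho_0-\inf\rho_0)$. So there is no blow-up if the oscillation of $\rho_0$ is below a threshold which depends only on $m$ and $A$. The density may be discontinuous, and, in contrast with \eqref{CPZ}, the threshold does not involve $u^3$.

\noindent(3) One has $\Omega_r(\rho)\le Cr^{1-\frac3p}\|\nabla\rho\|_{L^p}$. So blow-up forces $\|\nabla\rho(t)\|_{L^p}\ge c\,(T-t)^{\frac3{2p}-\frac12}$ near $T$ for $p>3$, which is the rate given by the scaling.
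\end{rmk}

A density with a large jump satisfies \eqref{osc}, so that Theorem \ref{th2} says nothing about density patches. To treat them, let $\cL_l$ be the set of \emph{laminates} $x\mapsto h(x\cdot e)$, where $|e|=1$ and $h:\R\to[m,m^{-1}]$ is a step function with at most $l$ jumps. We set
\[
\beta_{l,r}(\rho)\eqdefa\sup_{x\in\R^3}\ \inf_{\sigma\in\cL_l}\int_{|y|<1}|\rho(x+ry)-\sigma(y)|\,dy .
\]

\begin{thm}\label{th3}
Let a strong solution on $[0,T[$ satisfy \eqref{H} for some $q<\infty$. Assume that, for some integer $l$,
\begin{equation}\label{flat}
\lim_{r\to0}\ \sup_{0\le t<T}\beta_{l,r}(\rho(t))=0 .
\end{equation}
Then the solution does not blow up at $T$.
\end{thm}

\begin{rmk}
(1) Let $\rho(t)=c_0+\sum_jc_j{\bf 1}_{D_j(t)}$, with finitely many disjoint domains $D_j(t)$ whose boundaries are uniformly $C^1$ on $[0,T[$. Under magnification, each $D_j$ converges to a half-space, the whole space or the empty set. Disjoint half-spaces have parallel boundaries, so \eqref{flat} holds with $l=2$. The jumps may have any size, and the patches may collide at time $T$.

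\noindent(2) We do not know whether \eqref{H} with $q<\infty$ excludes blow-up for \emph{every} bounded density. By Theorems \ref{th2} and \ref{th3}, a counterexample would need a density which oscillates at all small scales and is not asymptotically layered. We do not treat vacuum, nor the larger space $L^3$ for the velocity. The constant $\varepsilon$ is obtained by compactness and is not explicit.
\end{rmk}

The paper is organized as follows. Section \ref{sec2} contains two energy estimates, both global in space, which replace the local energy method. Theorem \ref{th1} is proved in Section \ref{sec3}. Theorems \ref{th2} and \ref{th3} are proved in Section \ref{sec4}.

\smallskip
\noindent{\bf Notations.} We write $\|\cdot\|_p$ for the norm of $L^p(\R^3)$, $(\cdot|\cdot)$ for the inner product of $L^2(\R^3)$, and $D_t=\partial_t+u\cdot\nabla$. Unless otherwise stated, $C$ and $c$ are positive constants which depend only on $m$ and $A$.

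\section{Some estimates related to the splitting of frequencies}\label{sec2}

We shall use the Bernstein inequality in the following form: if $\widehat f$ is supported in a set $E$, then
\begin{equation}\label{bern}
\|f\|_p\le C|E|^{\frac12-\frac1p}\|f\|_2\qquad(2\le p\le\infty).
\end{equation}
Note also that $k_r(f)=k_1(rf(r\,\cdot))$, so that our estimates are invariant under \eqref{scaling}.

\begin{lem}\label{lemk}
Let $f\in L^2$ and $r,s>0$. The following hold with absolute constants.
\begin{itemize}
\item[(i)] If $f=g+h$, then $k_r(f)\le2\bigl(r^{-\frac12}\|g\|_2+r^{\frac12}\|\nabla h\|_2\bigr)$. In particular $k_r(f)\le2\max(r/s,s/r)^{\frac12}k_s(f)$.
\item[(ii)] $\|f\|_{L^2(B(x,r))}\le Cr^{\frac12}k_r(f)$ for all $x\in\R^3$.
\item[(iii)] $\|f\phi\|_2\le C\|f\|_{\Bi}\|\phi\|_3^{\frac12}\|\phi\|_\infty^{\frac12}$ and $\|f\|_4^2\le C\|f\|_{\Bi}\|\nabla f\|_2$.
\item[(iv)] If $f$ is a divergence free vector field, then $\|S_r\partial_3f\|_2\le Cr^{-\frac12}k_r(f^h)$.
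\end{itemize}
\end{lem}

\begin{proof}
For (i), we have $\|f-S_rf\|_2\le\|g\|_2+r\|\nabla h\|_2$ and $\|\nabla S_rf\|_2\le r^{-1}\|g\|_2+\|\nabla h\|_2$. The second assertion corresponds to $h=S_sf$. By Sobolev's inequality,
\[
\|f-S_rf\|_2\le r^{\frac12}k_r(f)\quad\text{and}\quad\|S_rf\|_6\le Cr^{-\frac12}k_r(f).
\]
This gives (ii). It also gives $\|f\phi\|_2\le Ck_r(f)\bigl(r^{\frac12}\|\phi\|_\infty+r^{-\frac12}\|\phi\|_3\bigr)$, and we choose $r=\|\phi\|_3/\|\phi\|_\infty$. Next, a dyadic decomposition yields
\[
\|f\|_4^2\le C\|f\|^2_{\dot H^{\frac34}}\le C\sum_{j\in\mathbb Z}\min\bigl(2^{\frac j2}\|f\|_{\Bi}^2,\,2^{-\frac j2}\|\nabla f\|_2^2\bigr)\le C\|f\|_{\Bi}\|\nabla f\|_2 .
\]
Finally (iv) follows from $\partial_3f^3=-\dv_hf^h$.
\end{proof}

By (i), $\|f\|_{\Bi}\le C\|f\|_{\Bq}$ with an absolute constant, and $k_r(f)\to0$ as $r\to0$ if $f\in\Bq$ with $q<\infty$.

Let $(\rho,u)$ be a strong solution, and let $f$ and $g$ have the same regularity as $u$. Since $u\in L^2_{\rm loc}([0,T[\,;L^\infty)$, we may test the density equation against $f\cdot g$. We get
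\begin{equation}\label{transport}
\frac d{dt}(\rho f|g)=(\rho D_tf|g)+(\rho f|D_tg).
\end{equation}

The next lemma uses a splitting in the spirit of C. Calder\'on \cite{Cal}; critical bounds for \eqref{INS} are derived from $L^2$ and $H^1$ bounds in \cite{Zh,HSWZ} too. The point here is that, thanks to \eqref{H}, the estimate is \emph{linear} in the size of $u$.

\begin{lem}\label{lemlin}
Assume \eqref{H} with $q=\infty$. Let $t_0\in[0,T[$, $r>0$ and $I=[t_0,t_0+r^2]\cap[0,T[$. Then
\begin{equation}\label{lin}
\sup_{t\in I}\|u(t)-S_ru(t_0)\|_2^2+\int_I\|\nabla u\|_2^2\,dt\le Cr\,k_r(u(t_0))^2 .
\end{equation}
Consequently, for $t\in I$,
\begin{equation}\label{lin2}
k_r(u(t))+r^{-\frac12}\|u(t)-u(t_0)\|_2\le Ck_r(u(t_0)).
\end{equation}
\end{lem}

\begin{proof}
By scaling we may take $r=1$. Let $N=k_1(u(t_0))$, $v=S_1u(t_0)$ and $w=u-v$. Then
\begin{equation}\label{eqw}
\rho D_tw-\Delta w+\nabla\Pi=\Delta v-\rho\,u\cdot\nabla v,\qquad\dv w=0 .
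\end{equation}
By \eqref{bern}, the norms $\|\Delta v\|_2$, $\|\nabla v\|_3$ and $\|\nabla v\|_\infty$ are at most $CN$. By Lemma \ref{lemk}(iv),
\begin{equation}\label{d3v}
\|\partial_3v\|_2+\|\partial_3v\|_3\le C .
\end{equation}
Hence Lemma \ref{lemk}(iii) gives
\[
\|u\cdot\nabla v\|_2\le\|u^h\cdot\nabla_hv\|_2+\|u^3\|_6\|\partial_3v\|_3\le C\bigl(N+\|\nabla u\|_2\bigr)\le C\bigl(N+\|\nabla w\|_2\bigr).
\]
We take the inner product of \eqref{eqw} with $w$ and use \eqref{transport}:
\[
\frac d{dt}(\rho w|w)+2\|\nabla w\|_2^2\le C\bigl(N+\|\nabla w\|_2\bigr)\|w\|_2\le\|\nabla w\|_2^2+C(\rho w|w)+CN^2 .
\]
As $\|w(t_0)\|_2\le N$, Gronwall's lemma gives \eqref{lin}. Then \eqref{lin2} follows from Lemma \ref{lemk}(i) and from $u(t)-u(t_0)=w(t)-w(t_0)$.
\end{proof}

Our second estimate shows that a singularity is visible at the parabolic scale. It takes the place of an $\varepsilon$-regularity theorem for \eqref{INS}.

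\begin{lem}\label{lemconc}
For any $K_1\ge1$ there is $c_0>0$, depending only on $m$ and $K_1$, with the following property. If a strong solution blows up at $T$, if $r^2\le T$ and if $\int_{T-r^2}^T\|\nabla u\|_2^2\,dt\le K_1r$, then
\[
\int_{B(x,r)}|u(t,y)|^2\,dy\ge c_0r\quad\text{for some }t\in[T-r^2,T[\text{ and some }x\in\R^3 .
\]
\end{lem}

\begin{proof}
We take $r=1$, and we assume that all these integrals are less than $c_0$. In this proof $C$ and $c$ depend only on $m$. Let $y(t)=\|\nabla u(t)\|_2^2$, and choose $t_1\in[T-1,T[$ with $y(t_1)\le K_1$. We test the momentum equation against $\partial_tu$, and we use $\|\Delta u\|_2\le\|\rho D_tu\|_2$. This gives
\[
y'+c\|\nabla^2u\|_2^2\le C\|u\cdot\nabla u\|_2^2 .
\]
Let $\varphi_\delta$ be a standard mollifier supported in $B(0,\delta)$, with $\delta\le1$. Then
\[
\|\varphi_\delta*u\|_\infty^2\le C\delta^{-3}c_0,\qquad
\|u-\varphi_\delta*u\|_3^2\le\|u-\varphi_\delta*u\|_2\|u-\varphi_\delta*u\|_6\le C\delta y .
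\]
Therefore
\[
y'+c\|\nabla^2u\|_2^2\le C\delta^{-3}c_0\,y+C\delta\,y\,\|\nabla^2u\|_2^2 .
\]
We choose $\delta$ such that $3C\delta K_1\le c$, and then $c_0$ such that $C\delta^{-3}c_0\le1$. As long as $y\le3K_1$, we have $y'\le y$, and so $y\le eK_1$. By continuity $y\le eK_1$ on $[t_1,T[$, which contradicts the blow-up.
\end{proof}

\section{The proof of Theorem \ref{th1}}\label{sec3}

Throughout this section we assume \eqref{H} with $q=\infty$. Lemma \ref{lemlin} allows $k_r$ to be multiplied by a constant each time the scale is halved. The following proposition shows that large values in fact decrease.

\begin{prop}\label{propcontr}
There are $\vartheta\in\,]0,\frac12]$ and $B>0$, depending only on $m$ and $A$, such that
\[
k_{\vartheta r}\bigl(u(t_0+r^2)\bigr)\le\frac12k_r(u(t_0))+B\qquad\text{whenever }0\le t_0<t_0+r^2<T .
\]
\end{prop}

\begin{proof}
We may take $t_0=0$ and $r=1$. As before, let $N=k_1(u(0))$, $v=S_1u(0)$ and $w=u-v$. We assume $N\ge1$ until the last step. By Lemma \ref{lemlin},
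\begin{equation}\label{basic}
\|\nabla v\|_2+\|w\|_{L^\infty(0,1;L^2)}+\|\nabla w\|_{L^2(0,1;L^2)}+\|\nabla u\|_{L^2(0,1;L^2)}\le CN .
\end{equation}

\smallskip\noindent{\bf Step 1.} The vertical variable is slow.

We define
\[
E\eqdefa\bigl\{\xi\in\R^3\ /\ |\xi|\le N^{\frac1{20}},\ |\xi_3|\le N^{-\frac9{10}}\bigr\},\qquad\text{so that}\quad|E|\le CN^{-\frac45}.
\]
Let $\cH$ be the space of divergence free $L^2$ fields whose Fourier transform is supported in $E$, and let $P$ be the orthogonal projector of $L^2$ on $\cH$. It commutes with derivatives, and $\Delta$ is a bounded operator on $\cH$.

We split the complement of $E$ according to whether $|\xi|>N^{\frac1{20}}$ or not. On the second part we apply Lemma \ref{lemk}(iv) to $u(t)$, together with \eqref{d3v}. This gives
\[
\|w-Pw\|_2\le N^{-\frac1{20}}\|\nabla w\|_2+CN^{\frac9{10}}N^{\frac1{40}} .
\]
Hence, by \eqref{basic},
\begin{equation}\label{slow}
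\|w-Pw\|_{L^2(0,1;L^2)}\le CN^{\frac{19}{20}} .
\end{equation}

\smallskip\noindent{\bf Step 2.} Convection is negligible on $\cH$.

Let $f\in\cH$ with $\|f\|_2=1$. By \eqref{bern} and Lemma \ref{lemk}(iii),
\begin{equation}\label{fest}
\|f\|_3\le CN^{-\frac2{15}},\qquad\bigl\|\,|u^h|\,f\bigr\|_2\le C|E|^{\frac13}\le CN^{-\frac4{15}} .
\end{equation}
A horizontal derivative of $f$ costs a factor $N^{\frac1{20}}$, whereas $\partial_3$ gains a factor $N^{-\frac9{10}}$. Thus
\[
\|u\cdot\nabla f\|_2\le\|u^h\cdot\nabla_hf\|_2+\|u^3\|_6\|\partial_3f\|_3\le CN^{-\frac{13}{60}}+CN^{-\frac{31}{30}}\|\nabla u\|_2 ,
\]
and \eqref{basic} yields
\begin{equation}\label{conv}
\int_0^1\|u\cdot\nabla f\|_2\,dt\le CN^{-\frac1{30}} .
\end{equation}
Similarly, \eqref{fest}, \eqref{d3v} and \eqref{basic} give
\begin{equation}\label{conv2}
\int_0^1\bigl|(\rho\,u\cdot\nabla v|f)\bigr|\,dt\le C\int_0^1\Bigl(\|\nabla v\|_2\bigl\|\,|u^h|\,f\bigr\|_2+\|u^3\|_6\|\partial_3v\|_2\|f\|_3\Bigr)dt\le CN^{\frac{13}{15}} .
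\end{equation}

For $f\in\cH$, let $\cM_tf\eqdefa P(\rho(t)f)$. This operator is self-adjoint on $\cH$, and $m\le\cM_t\le m^{-1}$. By \eqref{transport}, for time independent $f,g\in\cH$,
\[
\frac d{dt}(\cM_tf|g)=(\rho\,u\cdot\nabla f|g)+(\rho f|u\cdot\nabla g).
\]
So \eqref{conv} shows that the density is almost frozen as an operator on $\cH$:
\begin{equation}\label{frozen}
\|\cM_t-\cM_0\|_{\cL(\cH)}\le CN^{-\frac1{30}}\qquad(0\le t\le1).
\end{equation}

\smallskip\noindent{\bf Step 3.} Comparison with a linear gradient flow.

By \eqref{transport} and \eqref{eqw}, for $f\in\cH$,
\[
\frac d{dt}(\rho w|f)=(\Delta Pu|f)+(\rho w|u\cdot\nabla f)-(\rho\,u\cdot\nabla v|f).
\]
We integrate in time, and we use \eqref{basic}, \eqref{conv} and \eqref{conv2}. We obtain
\[
P(\rho w)(t)=P(\rho w)(0)+\Delta\int_0^t(Pw+Pv)\,dt'+G_1(t),\qquad\|G_1(t)\|_2\le CN^{\frac{29}{30}} .
\]
Let $G\eqdefa G_1-(\cM_t-\cM_0)Pw-P\bigl(\rho(w-Pw)\bigr)$. In view of \eqref{slow} and \eqref{frozen},
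\begin{equation}\label{approx}
\cM_0Pw(t)=P(\rho w)(0)+\Delta\int_0^t(Pw+Pv)\,dt'+G(t),\qquad\|G\|_{L^2(0,1;L^2)}\le CN^{\frac{29}{30}} .
\end{equation}
Let $\theta$ solve the linear differential equation in $\cH$
\[
\cM_0\theta'=\Delta(\theta+Pv),\qquad\cM_0\theta(0)=P(\rho w)(0).
\]
Testing it against $\theta$ gives $\int_0^1\|\nabla\theta\|_2^2\,dt\le CN^2$. Testing it against $\theta'$ gives
\[
\frac12\frac d{dt}\|\nabla(\theta+Pv)\|_2^2=-(\cM_0\theta'|\theta')\le0 .
\]
Therefore
\begin{equation}\label{theta}
\|\nabla\theta(t)\|_2\le CN\qquad\text{for }\tfrac12\le t\le1 .
\end{equation}
The difference $z\eqdefa Pw-\theta$ and its primitive $Z(t)\eqdefa\int_0^tz\,dt'$ satisfy $\cM_0z-\Delta Z=G$. We take the inner product with $z=Z'$ and integrate:
\[
m\int_0^1\|z\|_2^2\,dt+\frac12\|\nabla Z(1)\|_2^2\le\int_0^1(G|z)\,dt .
\]
Hence
\begin{equation}\label{zest}
\|z\|_{L^2(0,1;L^2)}\le CN^{\frac{29}{30}} .
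\end{equation}

\smallskip\noindent{\bf Step 4.} Conclusion.

We write $u=g+h$ with $g=w-Pw+z$ and $h=v+\theta$. Let $\vartheta\in\,]0,\frac12]$. By \eqref{slow} and \eqref{zest}, there is $t_1\in[1-\vartheta^2,1]$ such that $\|g(t_1)\|_2\le C\vartheta^{-1}N^{\frac{29}{30}}$. By \eqref{theta}, $\|\nabla h(t_1)\|_2\le CN$. We apply \eqref{lin2} from time $t_1$ with $r=\vartheta$, and then Lemma \ref{lemk}(i):
\[
k_\vartheta(u(1))\le Ck_\vartheta(u(t_1))\le C\bigl(\vartheta^{\frac12}N+\vartheta^{-\frac32}N^{\frac{29}{30}}\bigr),
\]
where $C$ is independent of $\vartheta$. We fix $\vartheta$ such that $C\vartheta^{\frac12}\le\frac14$. By Young's inequality, the right-hand side is then at most $\frac12N+B$. If $N<1$, we simply use $k_\vartheta(u(1))\le2\vartheta^{-\frac12}k_1(u(1))\le C\vartheta^{-\frac12}$, and we enlarge $B$.
\end{proof}

We can now prove Theorem \ref{th1}. Given $t\in\,]0,T[$ and $r>0$, let
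\[
r_j=\vartheta^{-j}r,\qquad t_0=t,\qquad t_j=t_{j-1}-r_j^2 ,
\]
and let $J$ be the largest integer such that $t_J\ge0$. Applying Proposition \ref{propcontr} $J$ times, we get
\[
k_r(u(t))\le2B+2^{-J}k_{r_J}(u(t_J)).
\]
Since $t_J<r_{J+1}^2$, Lemma \ref{lemk}(i) and \eqref{lin2} give
\[
k_{r_J}(u(t_J))\le Ck_{r_{J+1}}(u(t_J))\le Ck_{r_{J+1}}(u_0)\le C\|u_0\|_{\Bi}.
\]
Moreover $t<\sum_{j=1}^{J+1}r_j^2\le2\vartheta^{-2(J+1)}r^2$. If $\gamma$ is defined by $\vartheta^{2\gamma}=\frac12$, this means that $2^{-J}\le C\min(1,r^2/t)^\gamma$. This proves \eqref{apriori}. After enlarging $K$, \eqref{holder} follows from Lemma \ref{lemlin} with $t_0=s$ and $r=\sqrt{t-s}$. \qed

\section{The proof of Theorems \ref{th2} and \ref{th3}}\label{sec4}

\subsection{Outline of the proof}
As in \cite{ESS}, we magnify a singularity and apply backward uniqueness to the limit. There are three steps.

\noindent{\bf Step 1.} Theorem \ref{th1} gives compactness, and Lemma \ref{lemconc} shows that the limit is not zero. The limit velocity has finite energy and vanishes at the final time. No information on the pressure is used here.

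\noindent{\bf Step 2.} If \eqref{osc} fails, or if \eqref{flat} holds, the limit density is a laminate which does not depend on time. The limit momentum is then divergence free, so that the bad term disappears from the pressure.

\noindent{\bf Step 3.} The limit solves the classical Navier-Stokes system in each layer. We show that it vanishes, one layer after the other.

\subsection{Technical lemmas}
We say that $(\varrho,U)$ is an \emph{extinct solution} if $m\le\varrho\le m^{-1}$, if $\varrho$ is weak-$*$ continuous on $[-2,0]$, if
\[
U\in C([-2,0];L^2)\cap L^2(-2,0;H^1)\cap L^4(]-2,0[\times\R^3),\qquad\dv U=0,\qquad U(0)=0,
\]
and if the first two equations of \eqref{INS} hold in the sense of distributions, the second one being tested against divergence free fields.

\begin{lem}\label{lemcomp}
Let $(\rho_n,u_n)$ be strong solutions which blow up at times $T_n$ and satisfy \eqref{H} with the same $A$ and with finite exponents $q$. There are numbers $\bar r_n>0$ with the following property. For any choice of $r_n\in\,]0,\bar r_n]$, there are points $x_n$ such that a subsequence of
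\[
(\varrho_n,U_n)(t,x)\eqdefa(\rho_n,r_nu_n)(T_n+r_n^2t,\,x_n+r_nx)
\]
converges to an extinct solution $(\varrho,U)$ with $U\not\equiv0$. Moreover $\varrho_n(s_n)\rightharpoonup\varrho(s)$ weak-$*$ whenever $s_n\to s$ in $[-2,0]$.
\end{lem}

\begin{proof}
By \eqref{holder}, $u_n(t)$ has a limit $u_n(T_n)$ in $L^2$ as $t\to T_n$. By Fatou's lemma $u_n^h(T_n)\in\Bq$, so that $k_r(u_n^h(T_n))\to0$ as $r\to0$. Using also \eqref{apriori}, we choose $\bar r_n\le\frac12\sqrt{T_n}$ so small that, for $r\le n\bar r_n$ and $T_n/2\le t\le T_n$,
\[
k_r(u_n(t))\le K+1\qquad\text{and}\qquad k_r(u_n^h(T_n))\le\frac1n .
\]
Whatever $x_n$ is, we then have, for $r\le n$ and $t\in[-2,0]$,
\begin{equation}\label{unif}
k_r(U_n(t))\le K+1,\qquad k_r(U_n^h(0))\le\frac1n .
\end{equation}
For $n\ge2$, Lemma \ref{lemlin} gives
\begin{equation}\label{unif2}
\|U_n(t)-U_n(s)\|_2\le C|t-s|^{\frac14},\qquad\int_{-2}^0\|\nabla U_n\|_2^2\,dt\le C .
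\end{equation}
By Lemma \ref{lemconc}, we can choose $x_n$ such that
\begin{equation}\label{nonzero}
\sup_{-1\le t\le0}\|U_n(t)\|_{L^2(B(0,1))}\ge c .
\end{equation}

By \eqref{unif}, $U_n(t)-S_rU_n(t)$ is $O(r^{\frac12})$ in $L^2$, while $S_rU_n(t)$ is bounded in $\dot H^1\cap L^6$ for each $r$. Hence the $U_n(t)$ lie in a compact subset of $L^2_{\rm loc}$. By \eqref{unif2} and Ascoli's theorem, a subsequence converges to some $U$ in $C([-2,0];L^2_{\rm loc})$. It is not zero, because of \eqref{nonzero}. The density equation shows that $\varrho_n$ is equicontinuous in time for the weak-$*$ topology, so we may assume that it converges to some $\varrho$ in the stated sense. The strong convergence of $U_n$ allows us to pass to the limit in both equations.

By \eqref{unif} and Lemma \ref{lemk}(ii), $U^h(0)=0$. Thus $\partial_3U^3(0)=0$. But $U(0)\in L^2+L^6$, and a function of this space which does not depend on $x_3$ is zero. So $U(0)=0$. Now \eqref{unif2} gives $U\in C([-2,0];L^2)\cap L^2(-2,0;H^1)$. Finally, taking weak limits of $U_n(t)-S_rU_n(t)$ and $S_rU_n(t)$ and applying Lemma \ref{lemk}(i), we get $k_r(U(t))\le2(K+1)$ for all $r$. Hence $U\in L^4(]-2,0[\times\R^3)$ by Lemma \ref{lemk}(iii).
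\end{proof}

We now recall three known facts. The first one concerns suitable weak solutions $(U,Q)$ of the classical Navier-Stokes system with unit viscosity, that is, solutions which satisfy the local energy inequality.

\begin{itemize}
\item[(F1)] (\cite{CKN,Ser}, \cite[Lemma 2.2]{ESS}.) There is $\varepsilon_0>0$ such that, if
\[
\delta^{-2}\int_{t-\delta^2}^t\int_{B(x,\delta)}\bigl(|U|^3+|Q|^{\frac32}\bigr)\le\varepsilon_0 ,
\]
then each $\nabla^kU$ is continuous, and bounded by $C_k\delta^{-k-1}$, on the closure of $]t-\delta^2/4,t[\,\times B(x,\delta/2)$. Moreover, every point outside a set of zero one-dimensional parabolic Hausdorff measure has a neighborhood in which each $\nabla^kU$ is bounded.
\end{itemize}
The other two concern functions $\omega$ such that $\omega$, $\partial_t\omega$ and $\nabla^2\omega$ are square integrable on bounded subsets of the domain, and such that, for some constant $C_1$,
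\begin{equation}\label{diffineq}
|\partial_t\omega-\Delta\omega|\le C_1\bigl(|\omega|+|\nabla\omega|\bigr).
\end{equation}
\begin{itemize}
\item[(F2)] (\cite[Theorem 5.1]{ESS}.) If $\omega$ is bounded and satisfies \eqref{diffineq} in $]-\tau,0[\,\times\{x_3>R\}$, and if $\omega(0)=0$, then $\omega\equiv0$.
\item[(F3)] (\cite[Theorem 4.1]{ESS}.) If $\omega$ satisfies \eqref{diffineq} in $]t-\tau,t[\,\times B(x,\delta)$ and vanishes near $(t,x)$, then $\omega(t)=0$ in $B(x,\delta)$.
\end{itemize}

The next lemma is the final argument of \cite{ESS}, carried out in a half-space with no boundary condition.

\begin{lem}\label{lemhalf}
Let $H=\{x_3>b\}$ with $b\in\R$, and let $\kappa>0$. Assume that
\[
\kappa\bigl(\partial_tU+\dv(U\otimes U)\bigr)-\Delta U+\nabla Q=0,\qquad\dv U=0\qquad\text{in }]-2,0[\,\times H .
\]
Assume also that $U\in C([-2,0];L^2(H))$ with $U(0)=0$, and that $|U|^2$, $\nabla U$ and $Q$ belong to $L^2(]-2,0[\,\times H)$. Then $\curl U=0$ in $]-2,0[\,\times H$.
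\end{lem}

\begin{proof}
Replacing $(U,Q)$ by $(\kappa U,\kappa Q)(\kappa t,x)$, we reduce to $\kappa=1$ on an interval $]-\tau_0,0[$. Since $U\otimes U$, $\nabla U$ and $Q$ are square integrable, the local energy equality follows by mollification. So $(U,Q)$ is a suitable weak solution.

Let $\tau<\tau_0$ and $\delta=\sqrt{\tau_0-\tau}$. The integrals of $|U|^4+|Q|^2$ over $\{x_3>R\}$ tend to $0$ as $R\to\infty$. So, for $R$ large, (F1) applies at all points of $[-\tau,0]\times\{x_3\ge R\}$. On this set, the vorticity $\omega=\curl U$ is continuous and bounded, together with its space derivatives. It satisfies
\[
\partial_t\omega-\Delta\omega=\omega\cdot\nabla U-U\cdot\nabla\omega ,
\]
hence \eqref{diffineq}, and it vanishes at $t=0$. By (F2), $\omega=0$ in $]-\tau,0[\,\times\{x_3>R\}$.

By the last part of (F1), for almost every $t\in\,]-\tau,0[$, the vorticity satisfies \eqref{diffineq} near every point of $\{t\}\times H$. Fix such a $t$. Let $\mathcal O$ be the set of $x\in H$ such that $\omega$ vanishes in a space-time neighborhood of $(t,x)$. It is open and nonempty. Let $x\in H$ lie in its closure. Choose $\eta>0$ such that \eqref{diffineq} holds in $]t-\eta,t+\eta[\,\times B(x,2\eta)$, and choose $x'\in\mathcal O\cap B(x,\eta)$. By (F3), $\omega(s)=0$ in $B(x',\eta)$ for all $s$ close to $t$. Thus $x\in\mathcal O$. Since $H$ is connected, $\mathcal O=H$. We conclude by letting $\tau\to\tau_0$.
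\end{proof}

\begin{lem}\label{lemrigid}
Let $(\varrho,U)$ be an extinct solution whose density is independent of time and belongs to $\cL_l$ for some $l\ge0$. Then $U\equiv0$.
\end{lem}

\begin{proof}
The statement is invariant under rotations. After decreasing $l$ if necessary, we may therefore assume that $\varrho=\kappa_j$ on $\{b_j<x_3<b_{j+1}\}$ for $0\le j\le l$, where $b_0=-\infty$, $b_{l+1}=+\infty$ and $\kappa_j\ne\kappa_{j-1}$. The density equation reduces to
\begin{equation}\label{divm}
\dv(\varrho U)=0 .
\end{equation}
As $\dv U=0$, it follows that, for almost every $t$, the trace of $U^3(t)$ vanishes on each plane $\{x_3=b_j\}$, $1\le j\le l$.

Let $Q\eqdefa(-\Delta)^{-1}\dv\dv(\varrho U\otimes U)$. It belongs to $L^2(]-2,0[\,\times\R^3)$, because $U\in L^4$. We claim that
\begin{equation}\label{mom}
\partial_t(\varrho U)+\dv(\varrho U\otimes U)-\Delta U+\nabla Q=0 .
\end{equation}
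Indeed, the left-hand side is curl free by the weak formulation, and it is divergence free by \eqref{divm}. After integration against a test function of time, it is therefore a harmonic element of $H^{-1}(\R^3)$, hence zero.

We prove by downward induction on $j$ that $U=0$ on $H_j\eqdefa\{x_3>b_j\}$. Assume that $U=0$ on $H_{j+1}$, which is no assumption if $j=l$. Then $\varrho U=\kappa_jU$ on $H_j$, so that \eqref{mom} is the equation of Lemma \ref{lemhalf} there, with $\kappa=\kappa_j$. Hence $\curl U=0$ in $H_j$; if $j=0$, we apply the lemma in every half-space $\{x_3>b\}$. If $j\ge1$, we extend $U(t)$ from $H_j$ to $\R^3$ by reflection, evenly for $U^h$ and oddly for $U^3$. The extension belongs to $H^1$ for almost every $t$, since the trace of $U^3$ vanishes. In both cases we obtain a field of $H^1(\R^3)$ with zero curl and zero divergence. It vanishes, and so $U=0$ on $H_j$.
\end{proof}

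\subsection{The proof of Theorem \ref{th2}}
Assume that no $\varepsilon$ has the required property. Then there are solutions $(\rho_n,u_n)$ as in Lemma \ref{lemcomp} for which the left-hand side of \eqref{osc} is less than $1/n$. We can choose $r_n\le\bar r_n$ and $s_n\in[-1,0]$ such that
\[
\Omega_{r_n}\bigl(\rho_n(T_n+r_n^2s_n)\bigr)\le\frac1n,\qquad\text{that is,}\qquad\|\nabla e^\Delta\varrho_n(s_n)\|_\infty\le\frac1n .
\]
Let $(\varrho,U)$ be the limit given by Lemma \ref{lemcomp}. We may assume that $s_n\to s$. Then $\nabla e^\Delta\varrho(s)=0$, so that $\varrho(s)$ is a constant.

The field $U$ is divergence free and belongs to $L^2(-2,0;H^1)$. By the theorem of R. DiPerna and P.-L. Lions \cite[Theorem II.2]{DL}, bounded solutions of the transport equation associated with $U$ are unique, forward and backward in time. Hence $\varrho$ is constant on $[-2,0]\times\R^3$. Lemma \ref{lemrigid} with $l=0$ gives $U\equiv0$, a contradiction. This proves \eqref{osc}.

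Assume now that \eqref{critical} fails for a solution which blows up at $T$. Since $u\in C([0,T[\,;H^1)$, \eqref{H} holds for some $A$. By the characterization of Besov spaces with the heat flow, and by the embedding of $\dot B^{\frac3p}_{p,q}$ in $\dot B^0_{\infty,q}$ (see \cite[Chapter 2]{BCD}),
\[
\int_0^\infty\Omega_r(\rho(t))^q\,\frac{dr}r\le C_{p,q}\|\rho(t)-1\|^q_{\dot B^{\frac3p}_{p,q}},
\]
which stays bounded as $t\to T$. As $\Omega_r$ is weak-$*$ lower semicontinuous, Fatou's lemma shows that this integral is finite at $t=T$. Hence $\liminf_{r\to0}\Omega_r(\rho(T))=0$, which contradicts \eqref{osc}. \qed

\subsection{The proof of Theorem \ref{th3}}
Assume that the solution blows up at $T$. We apply Lemma \ref{lemcomp} to the constant sequence $(\rho,u)$, with $r_n\to0$. Let $(\varrho,U)$ be the limit.

The set $\cL_l$ is invariant under dilations, and it is compact in $L^1_{\rm loc}$. For $t\in[-2,0[$ and $R>0$, \eqref{flat} gives
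\[
\inf_{\sigma\in\cL_l}\int_{|y|<R}|\varrho_n(t,y)-\sigma(y)|\,dy\le R^3\sup_{0\le t'<T}\beta_{l,Rr_n}(\rho(t'))\longrightarrow0 .
\]
So $\varrho(t)$ coincides on $B(0,R)$ with an element of $\cL_l$. Letting $R\to\infty$ and using the compactness again, we get $\varrho(t)\in\cL_l$.

Let $-2\le s<t<0$. Each of $\varrho(s)$ and $\varrho(t)$ is invariant under the translations of a plane. Their difference is therefore invariant under the translations along some unit vector $e$. On the other hand,
\[
\varrho(t)-\varrho(s)=-\dv F\quad\text{with}\quad F\eqdefa\int_s^t\varrho U\,dt'\in L^2(\R^3).
\]
For any test function $\phi$ and any $\lambda\in\R$, we thus have
\[
\int\bigl(\varrho(t)-\varrho(s)\bigr)\phi\,dx=\int F(x)\cdot\nabla\phi(x-\lambda e)\,dx ,
\]
and the right-hand side tends to $0$ as $\lambda\to\infty$. Hence $\varrho$ does not depend on time. Lemma \ref{lemrigid} gives $U\equiv0$, a contradiction. This completes the proof of Theorem \ref{th3}. \qed

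\end{document}
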